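\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\newcommand{\BF}{\mathfrak{B}\mathfrak{F}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\iso}{\overset{\sim}{\longrightarrow}}
\newcommand{\into}{\hookrightarrow}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
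\newtheorem{prop}[equation]{Proposition}

\begin{document}

\title[Leavitt path algebras and the sign of the determinant]{Involution preserving homotopy of Leavitt path algebras and the sign of the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Leavitt path algebras of finite purely infinite simple graphs up to involution preserving polynomial homotopy equivalence, over an arbitrary commutative ring $\ell$ with involution and without matricial stabilization. If $-1$ is a sum of hermitian squares in $\ell$, the pointed Bowen-Franks group is a complete invariant. If it is not, a complete invariant consists of that group together with $\det(I-A)$, and two such algebras are homotopy equivalent only if they are $*$-isomorphic. In particular the complex Leavitt algebra $L_2$ and its Cuntz splice are not $*$-isomorphic, although their $C^*$-completions are.
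\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a finite directed graph, with vertex set $E^0$, edge set $E^1$ and incidence matrix $A_E$, and let $L(E)$ be its Leavitt path algebra over a nonzero commutative ring $\ell$ with involution \cite{lpabook}. This is a $*$-algebra. Over $\C$ with complex conjugation, it is dense in the graph $C^*$-algebra $C^*(E)$. The Bowen-Franks group of $E$ and its distinguished element are
\[
\BF(E)=\coker(I-A_E^t),\qquad [1]_E=\sum_{v\in E^0}[v].
\]
By work of Cuntz and R{\o}rdam \cite{ror}, two finite purely infinite simple graphs $E$ and $F$ have isomorphic $C^*$-algebras exactly when
\begin{equation}\label{intro:bf}
(\BF(E),[1]_E)\cong(\BF(F),[1]_F).
\end{equation}
The algebraic Kirchberg-Phillips question asks whether \eqref{intro:bf} also implies $L(E)\cong L(F)$; see \cite{survey}. Abrams, Louly, Pardo and Smith \cite{alps} proved, over a field, that it does if in addition
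\begin{equation}\label{intro:det}
\det(I-A_E)=\det(I-A_F).
\end{equation}
Under \eqref{intro:bf}, the two sides of \eqref{intro:det} can differ only by a sign.

Corti\~nas and Montero \cite[Theorem 6.1]{cm2} showed that over a field, \eqref{intro:bf} alone gives a polynomial homotopy equivalence. The involutive problem was taken up by Corti\~nas in \cite{cor}. He assumes that $\ell$ is regular supercoherent, that $2$ is invertible and that $-1$ is positive. He then obtains $*$-homomorphisms in both directions whose composites become $*$-homotopic to the identity after embedding in an algebra of $4\times 4$ matrices with an indefinite involution \cite[Theorem 1.1]{cor}. Our main theorem solves the classification problem for every $\ell$, with no stabilization. Its terms are explained after the statement.

\begin{thm}\label{intro:main}
Let $\ell$ be a nonzero commutative ring with involution, and let $E$ and $F$ be finite, purely infinite simple graphs.
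\begin{itemize}
\item[i)] If $-1$ is positive in $\ell$, then $L(E)$ and $L(F)$ are $*$-homotopy equivalent if and only if \eqref{intro:bf} holds.
\item[ii)] If $-1$ is not positive in $\ell$, then $L(E)$ and $L(F)$ are $*$-homotopy equivalent if and only if both \eqref{intro:bf} and \eqref{intro:det} hold.
\end{itemize}
\end{thm}

We say that $-1$ is \emph{positive} if $-1=\sum_j\lambda_j^*\lambda_j$ for finitely many $\lambda_j\in\ell$. The relation $\sim^*$ of \emph{$*$-homotopy} is the equivalence relation on $*$-homomorphisms $R\to S$ generated by identifying the evaluations at $0$ and $1$ of each $*$-homomorphism $R\to S[t]$, where $t^*=t$. A \emph{$*$-homotopy equivalence} is a $*$-homomorphism which has an inverse up to $\sim^*$. Forgetting involutions, one obtains the relation $\sim$ of homotopy.

Thus regularity, invertibility of $2$ and stabilization are all unnecessary, whereas positivity of $-1$ is precisely the condition under which the pointed Bowen-Franks group classifies. Part ii) rests on the following classification up to $*$-isomorphism.

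\begin{thm}\label{intro:iso}
Let $\ell$, $E$ and $F$ be as in Theorem \ref{intro:main}. Assume either that $-1$ is not positive in $\ell$, or that $\Z\subset\ell$ and the involution of $\ell$ is trivial. Then $L(E)$ and $L(F)$ are isomorphic as $*$-algebras over $\ell$ if and only if both \eqref{intro:bf} and \eqref{intro:det} hold.
\end{thm}

The graph with one vertex and two loops and its Cuntz splice have trivial Bowen-Franks groups, and determinants $-1$ and $1$. For their Leavitt path algebras $L_2$ and $L_{2^-}$ we get the following.

\begin{coro}\label{intro:splice}
The algebras $L_2$ and $L_{2^-}$ are $*$-homotopy equivalent if and only if $-1$ is positive in $\ell$. They are not $*$-isomorphic over $\C$, whether $\C$ carries complex conjugation or the trivial involution.
\end{coro}

Hence the involutive form of the algebraic Kirchberg-Phillips question has a negative answer over $\C$. The closest earlier result is due to Johansen and S{\o}rensen \cite{splice}, who proved that $L_2$ and $L_{2^-}$ are not $*$-isomorphic over $\Z$ and certain other subrings of $\C$, none of which is a field. Over those rings every $*$-isomorphism preserves the diagonal, so that the theorem of Matsumoto and Matui \cite{mm} applies. Diagonal preserving ring isomorphisms were excluded in \cite{abhs}. In the graded setting, Bilich and Dor-On \cite{bd} recently showed that graded Morita equivalence amounts to strong shift equivalence. The isomorphisms of Theorem \ref{intro:iso} need preserve neither the diagonal nor the grading. Our proof does make essential use of the involution, and we do not settle whether $L_2$ and $L_{2^-}$ are isomorphic as algebras without involution.

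Part i) of Theorem \ref{intro:main} comes from a lifting theorem in which a single pair of maps works for all ground rings. We write $M_\pm R$ for $M_2R$ with the involution $(a_{ij})^*=((-1)^{i+j}a_{ji}^*)$.

\begin{thm}\label{intro:lift}
Let $E$ and $F$ be finite, purely infinite simple graphs and $\xi:\BF(E)\iso\BF(F)$ an isomorphism with $\xi[1]_E=[1]_F$. There are unital $*$-homomorphisms $\phi:L_\Z(E)\to L_\Z(F)$ and $\psi:L_\Z(F)\to L_\Z(E)$, inducing $\xi$ and $\xi^{-1}$, whose scalar extensions to any $\ell$ satisfy the following, as well as the same assertions for $\phi\psi$.
\begin{itemize}
\item[i)] If $-1$ is positive in $\ell$, then $\psi\phi\sim^*\id_{L(E)}$.
\item[ii)] $\psi\phi\sim\id_{L(E)}$.
\item[iii)] $\diag(\psi\phi,\id)\sim^*\diag(\id,\id):L(E)\to M_\pm L(E)$.
\end{itemize}
\end{thm}

Part ii) extends the unital classification of \cite{cm2} from fields to all commutative rings. Part iii) is a counterpart of the stable result \cite[Theorem 14.1]{cor} which needs no hypothesis on $\ell$. Isomorphisms $\xi$ which do not preserve the distinguished element, which are also allowed in \cite{cor}, are treated in Theorem \ref{thm:nonunital}.

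Here is the plan of the article. Section \ref{sec:prelis} fixes notation and records two consequences of the failure of positivity. Section \ref{sec:mono} studies the partial isometries of $L_\Z(E)$ which are sums of monomials, and shows that $3$-cycles are connected to the identity by polynomial paths of unitaries when $-1$ is positive. Theorem \ref{intro:lift} is proved in Section \ref{sec:lift}. As in \cite{ror,cm2,cor}, homomorphisms are controlled by data of $K_0$ and $K_1$ type. However, we compare these data by Tietze transformations and Yoneda's lemma, so no $K$-theory of $\ell$ has to be computed.

The next three sections are independent of Sections \ref{sec:mono} and \ref{sec:lift}. Section \ref{sec:paths} shows that any algebra isomorphism $L(E)\cong L(F)$ over a field can be conjugated so as to send paths of $E$ to matrices over the path algebra of $F$. Section \ref{sec:det} defines a determinant for certain operators on infinite dimensional spaces with involution. In Section \ref{sec:hh} we apply it to a one parameter deformation of the Hochschild complex and obtain \eqref{intro:det}. The classification theorems are deduced in Section \ref{sec:class}.

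\section{Preliminaries}\label{sec:prelis}

\subsection*{Graphs and their algebras}
From now on, \emph{graph} means finite, purely infinite simple graph. Such a graph $E$ has no sinks. The vertices lying on cycles span a strongly connected subgraph $E_c$, the \emph{core}, which is not a single cycle. No edge leaves the core, and every path of length at least $|E^0|$ ends in it. Since the rest of $E$ is acyclic, $\BF(E_c)=\BF(E)$ and $\det(I-A_{E_c})=\det(I-A_E)$.

The $*$-algebra $L(E)=L_\ell(E)$ is generated by orthogonal self-adjoint idempotents $v\in E^0$ with sum $1$ and by the edges $e\in E^1$, subject to
\[
e=s(e)er(e),\qquad e^*f=\delta_{e,f}r(e),\qquad v=\sum_{s(e)=v}ee^*.
\]
Its involution is semilinear. It is spanned by the elements $\alpha\beta^*$, where $\alpha,\beta$ are paths, and is graded by $\deg\alpha\beta^*=|\alpha|-|\beta|$. Vertices count as paths of length $0$. The paths, together with the adjoints of the paths of positive length, are linearly independent. We call $\alpha$ and $\beta$ \emph{orthogonal} if $\alpha^*\beta=0$. See \cite{lpabook} for all this. If $k$ is a field, then
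\begin{equation}\label{eq:k0}
\BF(E)\iso K_0(L_k(E))\iso K_0(L_k(E)[t]),
\end{equation}
and $[1]_E$ goes to $[1]$; see \cite[Theorem 7.6]{abc}.

An idempotent of $R[t]$ that vanishes at $0$ or at $1$ is zero. Hence homotopy preserves unitality, and homotopy equivalences between unital algebras are unital. For a unital $*$-algebra $R$, we write $\cU(R)_0$ for the group of all $U(1)$, where $U\in R[t]$ is unitary and $U(0)=1$.

\subsection*{Positivity}
In the next two lemmas $\C$ carries complex conjugation.

\begin{lem}\label{lem:point}
If $\ell$ is a finitely generated ring and $-1$ is not positive in $\ell$, then there is a unital $*$-homomorphism $\ell\to\C$.
\end{lem}
\begin{proof}
The sums of elements $x^*x$ form a preordering of the fixed ring $\ell_0$ which does not contain $-1$. So there is a homomorphism $\rho$ from $\ell_0$ to a real closed field $K$ which is nonnegative on all $x^*x$ \cite[Sections 4.2 and 4.3]{bcr}. As $\ell$ is integral over $\ell_0$, it extends to $\rho:\ell\to K(i)$. For $x\in\ell$ we have $\rho(x+x^*)\in K$ and
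\[
\rho(x-x^*)^2=-\rho((x-x^*)^*(x-x^*))\le 0.
\]
Hence $\rho(x^*)$ is the conjugate of $\rho(x)$. The existence of a unital $*$-homomorphism $\ell\to K(i)$ amounts to the solvability in $K$ of finitely many polynomial equations over $\Z$. By Tarski's principle, they are also solvable in $\R$.
\end{proof}

\begin{lem}\label{lem:constant}
Two $*$-homotopic $*$-homomorphisms $L_\C(E)\to L_\C(F)$ are equal.
\end{lem}
\begin{proof}
Since $L_\C(F)\subset C^*(F)$, we have $\deg_t(y^*y)=2\deg_t(y)$ for every nonzero $y\in L_\C(F)[t]$. Thus self-adjoint idempotents are constant in $t$, and so is every $y$ for which $y^*y$ is idempotent. This applies to the images of vertices and edges under a $*$-homomorphism $L_\C(E)\to L_\C(F)[t]$.
\end{proof}

\section{Monomial partial isometries}\label{sec:mono}

Let $G$ be a graph. Let $\cS(G)\subset L_\Z(G)$ be the set of finite sums $\sum_i\alpha_i\beta_i^*$ in which $r(\alpha_i)=r(\beta_i)$, the $\alpha_i$ are pairwise orthogonal, and so are the $\beta_i$. When $L_\Z(G)$ is viewed as the convolution algebra of the graph groupoid \cite{cs}, these are the characteristic functions of the compact open bisections. So $\cS(G)$ is closed under products and adjoints, it contains $x+y$ whenever it contains $x,y$ and $x^*y=xy^*=0$, and its idempotents form a Boolean algebra.

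In this section and the next, a \emph{projection} is a nonzero idempotent of $\cS(G)$. For projections $p,q$ and $x\in\cS(G)$ with $x^*x=p$, we write $x:p\into q$ if $xx^*\le q$ and $x:p\iso q$ if $xx^*=q$. We call $xx^*$ the \emph{range} of $x$. The first two lemmas use standard arguments on purely infinite algebras and topological full groups; compare \cite{cuntz,matui}.

\begin{lem}\label{lem:room}
\leavevmode
\begin{itemize}
\item[i)] Given projections $p_1,\dots,p_n,q$, there are $x_i:p_i\into q$ whose ranges are orthogonal and have sum different from $q$.
\item[ii)] The classes of projections under $\iso$ form a group under orthogonal sum.
\end{itemize}
\end{lem}
\begin{proof}
For i) we may assume that all $p_i=1$ and that $q=\alpha\alpha^*$. Write $1=\sum\beta\beta^*$, where $\beta$ runs over the paths of length $|G^0|$; these end in the core. There are arbitrarily many pairwise orthogonal extensions of $\alpha$, and each can be extended further to end at any prescribed vertex of the core. This gives $n+1$ elements $1\into q$ with orthogonal ranges, of which we discard one. By i), the classes form a commutative semigroup in which every equation $a+x=b$ has a solution. Such a semigroup is a group.
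\end{proof}

Let $\Gamma(p)$ be the group of all $u:p\iso p$. Each $x:p\into q$ gives a homomorphism
\[
c_x:\Gamma(p)\to\Gamma(q),\qquad c_x(u)=xux^*+q-xx^*,
\]
and $c_yc_x=c_{yx}$. A \emph{$3$-cycle} in $\Gamma(p)$ is an element
\begin{equation}\label{eq:3cycle}
x_2x_1^*+x_3x_2^*+x_1x_3^*+p-\sum_{i=1}^3x_ix_i^*,
\end{equation}
where $x_1,x_2,x_3:q\into p$ have orthogonal ranges with sum different from $p$. Let $N(p)$ be the subgroup generated by the $3$-cycles. The maps $c_x$ send $3$-cycles to $3$-cycles. In particular, $N(p)$ is normal.

\begin{lem}\label{lem:k1}
Every $x:p\into q$ induces an isomorphism $\Gamma(p)/N(p)\iso\Gamma(q)/N(q)$, which does not depend on $x$.
\end{lem}
\begin{proof}
For $x,y:p\into q$, write $x\approx y$ if $c_x$ and $c_y$ agree modulo $N(q)$. If the ranges of $x$ and $y$ are orthogonal and their sum is not $q$, there is a $3$-cycle $g$ with $gx=y$. Then $c_y(u)=gc_x(u)g^{-1}$, so $x\approx y$. Suppose only that neither range is $q$. Choose orthogonal projections $a\le q-xx^*$ and $b\le q-yy^*$, and elements $x',y':p\into q$ with ranges strictly below $a$ and $b$. Then $x\approx x'\approx y'\approx y$.

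Next we show that $\Gamma(p)$ is generated by the subgroups $c_r\Gamma(r)$ with $r<p$, where $r$ is regarded as an element $r\into p$. Let $u\in\Gamma(p)$, and write $p$ as an orthogonal sum of projections $a_1,a_2,a_3$. For some $i$, the idempotent $a=a_1u^*a_iu$ is nonzero. Choose $r$ with $a_1\vee a_i<r<p$. Then $a$ and $uau^*$ are strictly below $r$, so by Lemma \ref{lem:room} ii) there is $w\in\Gamma(r)$ with $wa=ua$. Hence $c_r(w)^{-1}u\in c_{p-a}\Gamma(p-a)$, as required.

For arbitrary $x,y:p\into q$ and $r<p$ we have $xr\approx yr$ by the first paragraph. So $x\approx y$ by the second. Finally choose $z:q\into p$. Then $zx\approx p$ and $xz\approx q$, so $c_z$ induces an inverse to $c_x$.
\end{proof}

The next lemma is where the ground ring enters. The unitaries in its proof are the classical Eichler transformations.

\begin{lem}\label{lem:eichler}
Let $u\in N(p)$ and $R=pL_\ell(G)p$. Then $\diag(u,p)\in\cU(M_\pm R)_0$. If $-1$ is positive in $\ell$, then $u\in\cU(R)_0$.
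\end{lem}
\begin{proof}
We may assume that $u$ is the $3$-cycle \eqref{eq:3cycle}. Choose further elements $x_4,x_5,\ldots:q\into p$, as many as needed, so that all ranges are orthogonal. For the second assertion, work in $R$, write $-1=\sum_{j\ge1}\lambda_j^*\lambda_j$, and put $y=\sum_j\lambda_jx_{5+j}$. For the first, work in $M_\pm R$, identify $R$ with the upper left corner, and let $y$ be the matrix with lower left entry $x_1$ and other entries zero. In both cases $yq=y$, $y^*y=-q$ and $x_i^*y=0$ for $i\le5$. We write $1$ for the unit of the algebra in which we are working.

Put $b=x_4+y$ and $c=-x_5-y$, and let $a$ be either $a_1=x_1-x_2$ or $a_2=x_2-x_3$. Then
\[
a^*a=2q,\qquad b^*c=q,\qquad a^*b=a^*c=b^*b=c^*c=0.
\]
The element $n=ab^*-ba^*$ satisfies $n^*=-n$, $n^2=-2bb^*$ and $nb=0$. Therefore $\tau_b(t)=1+tn-t^2bb^*$ is unitary. So is the element $\tau_c(t)$ obtained by replacing $b$ with $c$. We claim that
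\begin{equation}\label{eq:weyl}
\tau_b(1)\tau_c(1)\tau_b(1)=(1-aa^*)(1-(b+c)(b+c)^*).
\end{equation}
Each side is $1$ plus an integral combination of the elements $zw^*$ with $z,w\in\{a,b,c\}$, whose coefficients are computed from the Gram matrix of $a,b,c$ alone. This integral matrix is nonsingular, so it suffices to compare the actions on the lattice with basis $a,b,c$. There $\tau_b(1)$ fixes $b$ and sends $a\mapsto a-2b$ and $c\mapsto c+a-b$, and symmetrically for $\tau_c(1)$. Thus both sides act by $a\mapsto-a$, $b\mapsto-c$, $c\mapsto-b$. This proves \eqref{eq:weyl}.

The two factors on the right of \eqref{eq:weyl} commute and have square $1$. Multiplying the identities for $a_1$ and $a_2$, we find that $(1-a_1a_1^*)(1-a_2a_2^*)$ is connected to $1$ by a unitary polynomial. This product is $u$ in the one case and $\diag(u,p)$ in the other.
\end{proof}

\section{Lifting isomorphisms of Bowen-Franks groups}\label{sec:lift}

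Let $\fM$ be the category whose objects are the graphs, and whose morphisms $G\to G'$ are the unital $*$-homomorphisms $L_\Z(G)\to L_\Z(G')$ sending edges into $\cS(G')$. Such a morphism maps $\cS(G)$ into $\cS(G')$. By Lemma \ref{lem:room} i) it annihilates no projection, so it sends $3$-cycles to $3$-cycles.

We attach a groupoid $\fP(G)$ to each graph $G$; compare the category of bisections used in \cite{li}. Its objects are the nonempty finite sequences $\mathbf p=(p_1,\dots,p_m)$ of projections. For each of them choose a row $z_{\mathbf p}$ of elements $p_i\into1$ with orthogonal ranges, and put $|\mathbf p|=z_{\mathbf p}z_{\mathbf p}^*$. Consider the matrices $x$ over $L_\Z(G)$ such that
\[
x^*x=\diag(\mathbf p),\qquad xx^*=\diag(\mathbf q),\qquad z_{\mathbf q}xz_{\mathbf p}^*\in\cS(G).
\]
Their entries lie in $\cS(G)$. An arrow $\mathbf p\to\mathbf q$ is a class of such matrices, where $x$ and $x'$ are identified if $z_{\mathbf p}x^*x'z_{\mathbf p}^*\in N(|\mathbf p|)$. Since the maps $c_x$ preserve $3$-cycles, this does not depend on the chosen rows, and is compatible with products and block sums.

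Concatenation and block sum give an associative bifunctor $\oplus$ on $\fP(G)$. Permuting the summands gives natural isomorphisms. A morphism of $\fM$ induces a functor which preserves $\oplus$, these permutations, and the object $1$. By Lemmas \ref{lem:room} ii) and \ref{lem:k1}, the functor $-\oplus\mathbf q$ is bijective on isomorphism classes and on automorphism groups. Hence
\begin{equation}\label{eq:picard}
-\oplus\mathbf q:\fP(G)\to\fP(G)\ \text{ is an equivalence for every }\mathbf q.
\end{equation}

A \emph{system} $\sigma$ consists of a finite set $Z$ of unknowns and a list of equations $a_i=b_i$ $(1\le i\le n)$, where $a_i$ and $b_i$ are nonempty words in $Z\sqcup\{\mathbf 1\}$. Its \emph{excess} is $n-|Z|$. Its \emph{relators} are the vectors $b_i-a_i\in\Z^{Z\sqcup\{\mathbf 1\}}$, and $M(\sigma)$ is the quotient of this group by the relators.

A \emph{solution} of $\sigma$ in $G$ is a family $\mathbf p=(\mathbf p_z)_{z\in Z}$ of objects of $\fP(G)$ together with arrows $x_i:a_i(\mathbf p)\to b_i(\mathbf p)$. Here words are evaluated by means of $\oplus$, and $\mathbf 1$ stands for the object $1$. An isomorphism of solutions is a family of arrows $y_z:\mathbf p_z\to\mathbf p'_z$ such that $b_i(y)x_i=x_i'a_i(y)$, where $y_{\mathbf 1}$ is the identity. The isomorphism classes of solutions form a set $\Sol_\sigma(G)$, which is a functor of $G\in\fM$. By \eqref{eq:k0} for $k=\Q$, each solution has a \emph{class map} $M(\sigma)\to\BF(G)$, $z\mapsto[\mathbf p_z]$, $\mathbf 1\mapsto[1]_G$.

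\begin{lem}\label{lem:tietze}
Let $\sigma$ and $\sigma'$ be systems of the same excess, and let $\xi:M(\sigma)\iso M(\sigma')$ preserve the class of $\mathbf 1$. Then there is a natural bijection $\eta:\Sol_\sigma\iso\Sol_{\sigma'}$ such that the class map of each $x$ is $\xi$ followed by the class map of $\eta(x)$.
\end{lem}
\begin{proof}
Each of the following operations changes $\Sol_\sigma$ by a natural bijection which respects class maps.
\begin{itemize}
\item[1)] Reorder the equations, reorder the letters of a word, or exchange the sides of an equation.
\item[2)] Replace $a_i=b_i$ by $a_ic=b_ic$ for a word $c$. Here $x_i$ is replaced by $x_i\oplus\id$.
\item[3)] Replace $a_i=b_i$ by $a_ia_j=b_ib_j$ for some $j\ne i$. Here $x_i$ is replaced by $x_i\oplus x_j$.
\item[4)] Add an unknown $z$ and an equation $za=b$, where $a$ and $b$ do not involve $z$. Here the bijection forgets the new data.
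\end{itemize}
This is clear for 1), and follows from \eqref{eq:picard} for the others. By 1) and 2), $\Sol_\sigma$ depends only on the list of relators. By 1) and 3), we may transform this list by any matrix in $GL_n(\Z)$. By 4), we may add an unknown $z$ with a relator $z-m$, for any $m\in\Z^{Z\sqcup\{\mathbf 1\}}$.

Add to $\sigma$ each unknown $z'$ of $\sigma'$, with a relator $z'-m$ where $m$ represents $\xi^{-1}[z']$. Enlarge $\sigma'$ in the same way, using $\xi$. The two new systems have the same unknowns and the same number $n''$ of relators. Both lists of relators generate the kernel $K$ of one and the same surjection $\Z^{Z\sqcup Z'\sqcup\{\mathbf 1\}}\to M(\sigma)$. As $K$ is free, any two surjections $\Z^{n''}\to K$ differ by an element of $GL_{n''}(\Z)$.
\end{proof}

For a graph $E$, let $\sigma_E$ be the system with unknowns $E^0$ and equations
\[
\prod_{s(e)=v}r(e)=v\quad(v\in E^0),\qquad\qquad\prod_{v\in E^0}v=\mathbf 1,
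\]
where the products denote concatenation in some fixed order. It has excess $1$, and $M(\sigma_E)=\BF(E)$, with $\mathbf 1$ corresponding to $[1]_E$. A morphism $\phi:E\to G$ of $\fM$ gives a solution, with objects $\phi(v)$ and with arrows the rows $(\phi(e))_{s(e)=v}$ and $(\phi(v))_{v\in E^0}$. Write $[\phi]$ for its isomorphism class. Its class map $\BF(E)\to\BF(G)$ is the map \emph{induced} by $\phi$.

\begin{lem}\label{lem:sol}
Every element of $\Sol_{\sigma_E}(G)$ is of the form $[\phi]$. If $[\phi]=[\phi']$, then there are $z\in N(1)$ and $u_v\in N(\phi(v))$ such that
\[
\phi'(v)=z\phi(v)z^*,\qquad\phi'(e)=zu_{s(e)}\phi(e)z^*\qquad(v\in E^0,\ e\in E^1).
\]
\end{lem}
\begin{proof}
Given a solution, represent its last arrow by a row. The blocks of this row are arrows $\mathbf p_v\to q_v$, where the $q_v$ are orthogonal projections with sum $1$. Transporting the solution along them, we may assume that $\mathbf p_v=q_v$ and that the last arrow is $(q_v)_v$. The other arrows are represented by rows $(x_e)_{s(e)=v}$ with $x_e^*x_f=\delta_{e,f}q_{r(e)}$ and $\sum_ex_ex_e^*=q_v$. So $\phi(v)=q_v$, $\phi(e)=x_e$ defines the required morphism.

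Now let $z_v:\phi(v)\iso\phi'(v)$ represent an isomorphism of solutions, and put $z=\sum_vz_v$. Compatibility with the last equation says that $z\in N(1)$. Compatibility with the equation at $v$ says that $u_v=\sum_{s(e)=v}z^*\phi'(e)z\phi(e)^*$ lies in $N(\phi(v))$. These elements satisfy the stated identities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:lift}]
Let $\eta:\Sol_{\sigma_E}\iso\Sol_{\sigma_F}$ be given by Lemma \ref{lem:tietze}. By Lemma \ref{lem:sol} there are $\phi:E\to F$ and $\psi:F\to E$ in $\fM$ with $\eta[\phi]=[\id_F]$ and $[\psi]=\eta[\id_E]$. They induce $\xi$ and $\xi^{-1}$. By naturality,
\[
\eta[\psi\phi]=\psi_*[\id_F]=\eta[\id_E],\qquad[\phi\psi]=\phi_*\eta[\id_E]=\eta[\phi]=[\id_F].
\]
Thus $[\psi\phi]=[\id_E]$ and $[\phi\psi]=[\id_F]$, and it suffices to treat $\psi\phi$. By Lemma \ref{lem:sol}, $\psi\phi(e)=zu_{s(e)}ez^*$ with $z\in N(1)$ and $u_v\in N(v)$.

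If $-1$ is positive, Lemma \ref{lem:eichler} gives unitaries $Z\in L(E)[t]$ from $1$ to $z$ and $U_v\in vL(E)v[t]$ from $v$ to $u_v$. Then
\[
v\mapsto ZvZ^*,\qquad e\mapsto ZU_{s(e)}eZ^*
\]
defines a $*$-homotopy from the identity to $\psi\phi$. This proves i). The same formulas, with $\diag(v,v)$ and $\diag(e,e)$ in place of $v$ and $e$, and with the paths provided by the first assertion of Lemma \ref{lem:eichler}, prove iii). In $\Z\times\Z$ with the exchange involution we have $-1=x^*x$ for $x=(1,-1)$. Applying i) to this ring and projecting onto the first factor gives ii) over $\Z$, and hence over every $\ell$.
\end{proof}

\section{Comparing path subalgebras}\label{sec:paths}

In this section the ground ring is an arbitrary field $k$, and isomorphisms need not preserve involutions. Let $P_E\subset L(E)$ be the span of the paths and $J_E$ that of the paths of positive length. Then $J_E^n$ is spanned by the paths of length at least $n$. We shall often use that
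\begin{equation}\label{eq:long}
\sum_{|\alpha|=n}\alpha\alpha^*=1\ \text{ for all }n,\qquad\text{and}\qquad aJ_E^n\subset P_E\ \text{ for each }a\in L(E)\text{ and }n\gg0.
\end{equation}
The following lemma can be extracted from the work of Ara and Brustenga \cite{ab}. We give a direct proof.

\begin{lem}\label{lem:fp}
A finitely presented simple left $L(E)$-module $V$ is finitely generated over $P_E$.
\end{lem}
\begin{proof}
Put $L=L(E)$ and $D=\bigoplus_vkv$, and let $0\ne\zeta\in V$. The annihilator of $\zeta$ is finitely generated. By \eqref{eq:long} and its adjoint, there is $n\ge1$ such that it is generated by linear combinations of elements $\alpha^*$ with $|\alpha|\le n$. Let $V_m$ be the span of the $\alpha^*\zeta$ with $|\alpha|\le m$. It suffices to show that $V_n=V_{n-1}$, for then $V_n$ contains all $\alpha^*\zeta$ and $V=P_EV_n$.

Let $\tilde V$ be the cokernel of
\[
1-\tau:L\otimes_DV_{n-1}\to L\otimes_DV_n,\qquad\tau(a\otimes w)=\sum_eae\otimes e^*w.
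\]
In $\tilde V$ we have $e^*\otimes w=1\otimes e^*w$ for $w\in V_{n-1}$. Hence $\alpha^*\otimes\zeta=1\otimes\alpha^*\zeta$ for $|\alpha|\le n$. It follows that $\zeta\mapsto1\otimes\zeta$ defines an $L$-linear map $V\to\tilde V$, which sends each $w\in V_n$ to $1\otimes w$.

Suppose that there is $w=vw\in V_n\setminus V_{n-1}$, with $v\in E^0$. Choose a $D$-linear retraction $\pi:V_n\to V_{n-1}$ with $\pi(w)=0$. If $a\in Lv$ and $aw=0$, then $a\otimes w=(1-\tau)x$ for some $x\in L\otimes_DV_{n-1}$. Thus $x=(1\otimes\pi)\tau x$. As $(1\otimes\pi)\tau$ raises the degree of the first factor by one, $x=0$, and so $a=0$. Therefore $Lv$ embeds in $V$ and is simple. This is impossible, because $v$ is a sum of two nonzero orthogonal idempotents.
\end{proof}

For the rest of the section, fix a $k$-algebra isomorphism and use it to identify $L=L(E)=L(F)$.

\begin{prop}\label{prop:bounded}
There is a finite dimensional subspace $U\subset L$ such that $P_F\subset P_EU$. Consequently $P_FJ_E^n\subset P_E$ and, by symmetry, $P_EJ_F^n\subset P_F$ for $n\gg0$.
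\end{prop}
\begin{proof}
Fix a cycle $c$ of $F$. Let $V$ be the vector space with basis the infinite paths of $F$ which are tail equivalent to $c^\infty$. It is an $L(F)$-module, on which an edge $f$ acts by prefixing $f$, and $f^*$ by deleting an initial $f$, the result being zero when this is impossible. This module is simple \cite[Theorem 3.3]{chen} and finitely presented \cite[Theorem 2.8]{amt}. By Lemma \ref{lem:fp}, applied to $E$, we have $V=P_EV_0$ with $\dim V_0<\infty$.

It suffices to find $U$ with $P_Fw\subset P_EU$ for a given $w\in F^0$. Infinitely many basis elements of $V$ start at $w$, and only finitely many are periodic. Choose one, $x$, which starts at $w$ and is not periodic. Then the paths $\alpha x$ with $r(\alpha)=w$ are distinct. Define a linear map $\rho:V\to L$ by $\rho(\alpha x)=\alpha$, and $\rho=0$ on the other basis elements. Its image is $P_Fw$.

The map $\rho$ commutes with the vertices of $F$. It commutes with an edge $f$ on every basis element $y$ with $fy\ne x$, and with $f^*$ on every basis element other than $x$. The elements $a\in L$ such that $\rho a-a\rho$ has finite rank form a subalgebra, which is therefore all of $L$. Let $U$ be the sum of $\rho(V_0)$ and the images of $\rho a-a\rho$ for $a\in E^0\cup E^1$. Then $\dim U<\infty$, and induction on the length of paths gives $\rho(P_EV_0)\subset P_EU$.
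\end{proof}

\begin{prop}\label{prop:normal}
There are a finite set $\Sigma$, maps $s:\Sigma\to E^0$ and $r:\Sigma\to F^0$, and elements $\theta_i\in s(i)Lr(i)$ and $\eta_i\in r(i)Ls(i)$ $(i\in\Sigma)$ with the following properties.
\begin{itemize}
\item[i)] $\eta_i\theta_j=\delta_{i,j}r(i)$ and $\sum_i\theta_i\eta_i=1$. In particular, $a\mapsto\hat a=(\eta_ia\theta_j)_{i,j}$ is multiplicative.
\item[ii)] For $a\in P_E$, the elements $a\theta_j$ and the entries of $\hat a$ lie in $P_F$.
\item[iii)] For every $m$ there is $n$ such that the entries of $\hat a$ lie in $J_F^m$ for all $a\in J_E^n$.
\end{itemize}
\end{prop}
\begin{proof}
Put
\[
C=\{x\in L:P_Ex\subset P_F\},\qquad C'=\{x\in L:P_Fx\subset P_E\}.
\]
Then $C$ is a right ideal of $P_F$ with $P_EC=C$, and symmetrically for $C'$. By Proposition \ref{prop:bounded}, $C\supset J_F^n$ and $C'\supset J_E^n$ for some $n$. So $C=\bigoplus_{v\in E^0}vC$ is finitely generated over $P_F$, and $CL=C'L=L$.

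Order the paths of $F$ by length and then lexicographically. The leading paths of the nonzero elements of $vC$ form a set closed under extension on the right. For each path $\mu$ in this set having no proper initial segment in it, choose an element of $vCr(\mu)$ with leading path $\mu$. Let $(\theta_i)_{i\in\Sigma}$ be the family of all these elements, for all $v$, with $s(i)=v$ and $r(i)=r(\mu)$. Comparing leading paths shows that the $\theta_i\alpha$ with $s(i)=v$ and $s(\alpha)=r(i)$ form a basis of $vC$. Thus $(a_i)\mapsto\sum_i\theta_ia_i$ is an isomorphism $\bigoplus_ir(i)P_F\iso C$, and $\Sigma$ is finite.

The same formula defines a surjection $\bigoplus_ir(i)L\to L$. It is injective: if $\sum_i\theta_ia_i=0$, then $a_i\alpha=0$ for all sufficiently long paths $\alpha$ of $F$, and so $a_i=0$, both by \eqref{eq:long}. The inverse is given by left multiplication by elements $\eta_i$, which satisfy i). Since $\eta_iv\theta_j=\delta_{v,s(i)}\eta_i\theta_j$ for all $j$, we have $\eta_i=\eta_is(i)$. Moreover $\eta_iC\subset P_F$, which gives ii).

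Finally, $\mathfrak a=CJ_FC'$ is a right ideal of $P_E$ with $\mathfrak aL=L$. By \eqref{eq:long} it contains some $J_E^{n_0}$. Since $C'C\subset P_EC\subset P_F$, we get $J_E^{n_0}C\subset CJ_F$. This is iii) for $m=1$. The general case follows by multiplicativity.
\end{proof}

\section{A determinant for polarized spaces}\label{sec:det}

In this section and the next, the ground ring is $\C$, with either complex conjugation or the trivial involution. For linear maps we write $S\equiv T$ if $S-T$ has finite rank. Recall that an operator $T\equiv1$ has a determinant, computed on any finite dimensional subspace containing the image of $T-1$. No topology on vector spaces is used.

A \emph{polarized space} is a vector space $V$ with a semilinear involution $*$ and a linear operator $S$ such that $S^2\equiv1$ and $S(x^*)=-(Sx)^*$. A \emph{morphism} is a linear map $T$ which commutes with $*$ and satisfies $TS\equiv ST$. Bijective morphisms are isomorphisms. The image of an idempotent morphism $\Pi$ is polarized by $\Pi S\Pi$, and then $V\cong\Pi V\oplus(1-\Pi)V$. The basic example is a $\Z$-graded space with $\dim V_0<\infty$ and $V_n^*=V_{-n}$, where $S$ is the sign of the degree.

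For an automorphism $T\equiv1$ of a polarized space, put
\[
\chi(T)=\begin{cases}\sgn\det T&\text{for complex conjugation,}\\
\det(T|_{\{x^*=x\}})/\det(T|_{\{x^*=-x\}})&\text{for the trivial involution.}\end{cases}
\]
In the first case $\det T$ is real, as $T$ commutes with $*$. In both cases $\chi$ is multiplicative and invariant under conjugation by automorphisms. We extend it to all automorphisms. For complex conjugation, the result is an algebraic form of the $\Z/2\Z$-index on the restricted orthogonal group \cite{cho}.

\begin{prop}\label{prop:delta}
One can assign $\Delta(T)\in\C^\times$ to every automorphism $T$ of a polarized space in such a way that the following hold.
\begin{itemize}
\item[i)] $\Delta$ is multiplicative under composition and direct sums, and invariant under isomorphisms of polarized spaces.
\item[ii)] If $V$ is graded as above and $T$ preserves $V_{>0}$, $V_0$ and $V_{<0}$, then $\Delta(T)=\chi(T|_{V_0})$.
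\item[iii)] If $T(t)$ is an invertible element of the ring of polynomials with coefficients in the endomorphisms of a polarized space, then $\Delta(T(0))=\Delta(T(1))$. In particular $\Delta$ is $1$ on unipotent automorphisms.
\end{itemize}
\end{prop}
\begin{proof}
Put $V_\pm=\Ker(S\mp1)$. These spaces are exchanged by $*$, and their sum $\Ker(S^2-1)$ has finite codimension. Choose a $*$-invariant complement $V_0$. For an operator $M$ on $V_+$, let $\bar M$ be the operator $x\mapsto(Mx^*)^*$ on $V_-$. Call an automorphism of $V=V_+\oplus V_0\oplus V_-$ \emph{standard} if it has the form $M\oplus1\oplus\bar M$. If such an automorphism is $\equiv1$, then $\chi$ is $1$ on it. Indeed its determinant is $|\det M|^2$ in the first case, while in the second case both determinants defining $\chi$ equal $\det M$.

Let $T$ be an automorphism, and let $M$ be the compression of $T^{-1}$ to $V_+$. Then $T^{-1}\equiv M\oplus1\oplus\bar M$. Hence $M$ has finite dimensional kernel and cokernel, and twice its index is zero. So a finite rank perturbation of $M$ is invertible, and there is a standard $Z$ with $ZT\equiv1$. Set
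\[
\Delta(T)=\chi(ZT).
\]
By the previous paragraph, this does not depend on $Z$. It is multiplicative, because $Z_2Z_1T_1T_2=Z_2(Z_1T_1)Z_2^{-1}\cdot Z_2T_2$, and it is clearly compatible with direct sums. If $\varphi:V\to V'$ is an isomorphism, then $T\oplus1$ and $1\oplus\varphi T\varphi^{-1}$ are conjugate automorphisms of $V\oplus V'$, so $\Delta(T)=\Delta(\varphi T\varphi^{-1})$. Taking $\varphi=\id$ shows that the choice of $V_0$ is immaterial. This proves i), and ii) is immediate.

For iii), let $t$ range over the fixed field, which is $\R$ or $\C$. Write $T(t)^{-1}=\sum_jT_jt^j$, and let $M_j$ be the compression of $T_j$ to $V_+$. Given $t_0$, choose a standard $Z$ with $ZT(t_0)\equiv1$, and put
\[
Z(t)=Z+\sum_j(t^j-t_0^j)(M_j\oplus0\oplus\bar M_j).
\]
Then $Z(t)T(t)-1$ is a polynomial with coefficients of finite rank. So $p(t)=\det(Z(t)T(t))$ is a polynomial, and $p(t_0)\ne0$. Wherever $p(t)\neq0$, the operator $Z(t)$ is a standard automorphism and $\Delta(T(t))=\chi(Z(t)T(t))$. In the first case, $\Delta(T(t))$ is therefore locally constant on $\R$. In the second, it is a regular function without zeros on the affine line over $\C$. In both cases it is constant. The last assertion follows by considering $1+tN$ with $N$ nilpotent.
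\end{proof}

By i) and iii), $\Delta$ obeys the usual rules for block matrices. In particular, if $T=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ and $a$ are automorphisms, then
\begin{equation}\label{eq:schur}
\Delta(T)=\Delta(a)\Delta(d-ca^{-1}b),
\end{equation}
and the inverse of $d-ca^{-1}b$ is the lower right block of $T^{-1}$.

\begin{lem}\label{lem:nil}
Let $V'\subset V$ be polarized spaces such that the inclusion $\iota$ is a morphism. Let $T$ be an endomorphism of $V$ with $TV'\subset V'$ and $T^nV\subset V'$ for some $n$. If $1-T$ is bijective on $V'$, then it is bijective on $V$, and $\Delta(1-T)=\Delta((1-T)|_{V'})$.
\end{lem}
\begin{proof}
The subspace $V'_+\cap V_+$ has finite codimension in $V'_+$. Choose a retraction $M$ of $V_+$ onto it. Then $\rho=M\oplus0\oplus\bar M$ is a morphism $V\to V'$ with $\rho\iota\equiv1$. Let $\rho'$ be any linear left inverse of $\iota$ that commutes with $*$. Then $\rho+(1-\rho\iota)\rho'$ is a morphism and a left inverse of $\iota$. So $V\cong V'\oplus V''$ as polarized spaces. In this decomposition $1-T$ is block triangular, and its second diagonal block is unipotent.
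\end{proof}

\section{Hochschild homology and invariance of the determinant}\label{sec:hh}

Let $L=L(E)$ and $D=\bigoplus_v\C v$. The bimodule $Q_E=L\otimes_DL=\bigoplus_vLv\otimes vL$ is projective, and carries the involution $(a\otimes b)^*=b^*\otimes a^*$. The following resolution is known; see \cite{clw}.

\begin{lem}\label{lem:resol}
Put $\partial(a\otimes b)=a\otimes b-\sum_eae\otimes e^*b$. Then
\[
0\to Q_E\overset{\partial}{\longrightarrow}Q_E\longrightarrow L\to0,
\]
where the second map is multiplication, is an exact sequence of bimodules whose maps commute with $*$.
\end{lem}
\begin{proof}
The assignments $\delta(v)=0$, $\delta(e)=1\otimes e$ and $\delta(e^*)=-e^*\otimes1$ respect the defining relations, and give a derivation $\delta:L\to Q_E$. We have $\partial\delta(a)=1\otimes a-a\otimes1$ on generators, hence for all $a$. These elements generate the kernel of multiplication. The map $a\otimes b\mapsto a\delta(b)$ is a left inverse of $\partial$, because $a\delta(b)-\sum_eae\delta(e^*b)=a\otimes b$. The rest is clear.
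\end{proof}

Tensoring with a bimodule $\Lambda$, we see that $HH_*(L,\Lambda)$ is the homology of
\begin{equation}\label{eq:complex}
\bigoplus_vv\cdot\Lambda\cdot v\overset{1-T}{\longrightarrow}\bigoplus_vv\cdot\Lambda\cdot v,\qquad T(x)=\sum_ee^*\cdot x\cdot e.
\end{equation}
We describe this for $\Lambda=L$, assuming $\det(I-A_E)\ne0$; compare \cite{ac}. Put
\[
W_E=P_E+P_E^*,\qquad X_E=\bigoplus_vvW_Ev.
\]
Note that $P_E^*W_EP_E\subset W_E$. The space $X_E$ is graded, and hence polarized. It is $T$-invariant, and by \eqref{eq:long}, $T$ is locally nilpotent on the quotient of $\bigoplus_vvLv$ by $X_E$. So $1-T:X_E\to X_E$ also computes $HH_*(L)$.

In degree $0$, $T$ acts on $\C^{E^0}$ as $A_E^t$. In degree $n>0$, $X_E$ has as a basis the closed paths of length $n$, and $T$ rotates them, so $T^n=1$ there. Hence
\begin{equation}\label{eq:split}
X_E=H_E\oplus X_E',\qquad H_E=\Ker(1-T),\qquad X'_E=(1-T)X_E,
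\end{equation}
as graded spaces. The space $H_E=H_E^+\oplus H_E^-$ has only a positive and a negative part. By Proposition \ref{prop:delta} ii),
\begin{equation}\label{eq:core}
\Delta((1-T)|_{X'_E})=\chi(I-A_E^t).
\end{equation}
This is $\sgn\det(I-A_E)$ for complex conjugation, and $\det(I-A_E)$ for the trivial involution.

By \eqref{eq:split}, both $HH_0(L)$ and $HH_1(L)$ are identified with $H_E$. The positive parts have the following descriptions, where $B:HH_0(L)\to HH_1(L)$, $[a]\mapsto[1\otimes a]$, is Connes' operator:
\begin{equation}\label{eq:plus}
H_E^+=[P_E]\subset HH_0(L),\qquad H_E^+=B[P_E]\subset HH_1(L).
\end{equation}
The first holds because vertices and nonclosed paths have class zero. For the second, map the bar resolution to that of Lemma \ref{lem:resol} by $1\otimes a\otimes1\mapsto-\delta(a)$ in degree one. For a closed path $\alpha$, this sends the cycle $1\otimes\alpha$ to minus the sum of the rotations of $\alpha$. These sums span $H_E^+$.

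\begin{thm}\label{thm:det}
Let $\C$ carry complex conjugation or the trivial involution. If $L_\C(E)$ and $L_\C(F)$ are isomorphic $*$-algebras, then $\det(I-A_E)=\det(I-A_F)$.
\end{thm}

The idea is to weight the complex \eqref{eq:complex} of $E$ by the grading of $F$. This is modelled on the use of zeta functions with weights in symbolic dynamics \cite{bh}.

\begin{proof}
By \eqref{eq:k0}, $\BF(E)\cong\BF(F)$, so the determinants have the same absolute value. We may thus assume that they are nonzero, and it suffices to prove that $\chi(I-A_E^t)=\chi(I-A_F^t)$. Identify $L=L(E)=L(F)$ as $*$-algebras, and use the notation of Proposition \ref{prop:normal}.

\emph{Step 1: the deformed complexes.} Let $\Lambda=L[t,t^{-1}]$, with $t^*=t$. Let $\gamma:L\to\Lambda$ be the homomorphism which multiplies elements of $F$-degree $n$ by $t^n$. Make $\Lambda$ a bimodule by
\[
a\cdot x\cdot b=\gamma(a^*)^*x\gamma(b).
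\]
Then $(a\cdot x\cdot b)^*=b^*\cdot x^*\cdot a^*$, and at $t=1$ we recover the bimodule $L$. For the graph $F$, the complex \eqref{eq:complex} is
\[
d'=1-T':\mathbb Y\to\mathbb Y,\qquad\mathbb Y=\bigoplus_{w\in F^0}w\Lambda w,\qquad T'(y)=t^2\sum_{f\in F^1}f^*yf.
\]
For $E$ we use the coordinates $x\mapsto(\theta_i^*\cdot x\cdot\theta_j)_{i,j}$, with inverse $b\mapsto\sum_{i,j}\eta_i^*\cdot b_{ij}\cdot\eta_j$. The complex becomes
\[
d=1-T:\mathbb X\to\mathbb X,\qquad\mathbb X=\bigoplus_{s(i)=s(j)}r(i)\Lambda r(j),\qquad T(b)=\sum_{e\in E^1}\gamma(\hat e)^*b\gamma(\hat e).
\]
Here elements of $\mathbb X$ are regarded as matrices, and the involution is the matrix adjoint.

Let $X\subset\mathbb X$ and $Y=X_F\subset\mathbb Y$ consist of the elements with entries in $W_F$. Both are graded by $F$-degree, with finite dimensional components, and so are polarized. By Proposition \ref{prop:normal} ii), $T$ preserves $X[t]$. Clearly $T'$ preserves $Y[t]$.

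Call a map between any two of the spaces $\mathbb X,\mathbb Y$ \emph{elementary} if it commutes with $*$ and each of its components has the form $x\mapsto\sum_ka_kxb_k$, for finitely many $a_k,b_k\in\Lambda$. Such a map changes $F$-degrees by a bounded amount, so it commutes with the sign of the degree on all but finitely many homogeneous components. Therefore an elementary map which sends $X[t]$ into $Y[t]$ restricts to a polynomial in $t$ whose coefficients are morphisms $X\to Y$. The same holds for the other pairs of spaces.

We claim that
\begin{equation}\label{eq:absorb}
T^N\Phi(X[t])\subset tX[t]\quad\text{for every elementary }\Phi:\mathbb X\to\mathbb X\text{ and }N\gg0,
\end{equation}
and likewise for the other pairs of spaces, with $T'$ in place of $T$ when the target is $\mathbb Y$. Let $W^{(m)}$ be the span of the $\alpha\beta^*$, for paths $\alpha,\beta$ of $F$ with $\min(|\alpha|,|\beta|)\le m$. Multiplication on either side by a generator of $L(F)$ sends $W^{(m)}$ into $W^{(m+1)}$. So the entries of the elements of $\Phi(X[t])$ lie in $t^{-m}W^{(m)}[t]$ for some $m\ge1$. Moreover $(J_F^m)^*W^{(m)}J_F^m\subset W_F$. Now
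\[
T^N(b)=\sum_{|\alpha|=N}\gamma(\hat\alpha)^*b\gamma(\hat\alpha),
\]
where $\alpha$ runs over paths of $E$. By Proposition \ref{prop:normal} iii), the entries of $\gamma(\hat\alpha)$ lie in $t^mJ_F^m[t]$ for $N\gg0$. This proves \eqref{eq:absorb}. The other cases are identical.

\emph{Step 2: an invertible polynomial family.} The resolutions of $L$ given by Lemma \ref{lem:resol} for $E$ and for $F$ are homotopy equivalent, by chain maps lifting the identity of $L$. Replacing each chain map $\varphi$ by $x\mapsto(\varphi(x)+\varphi(x^*)^*)/2$, we may assume that they commute with $*$. The homotopies are unique, since $\partial$ is injective, so they commute with $*$ too. Tensoring with $\Lambda$ gives elementary maps $f_0,f_1:\mathbb X\to\mathbb Y$, $g_0,g_1:\mathbb Y\to\mathbb X$, $h$ and $h'$ such that
\begin{equation}\label{eq:htpy}
\begin{aligned}
f_0d&=d'f_1,&\quad1-g_0f_0&=dh,&\quad1-g_1f_1&=hd,\\
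g_0d'&=dg_1,&1-f_0g_0&=d'h',&1-f_1g_1&=h'd'.
\end{aligned}
\end{equation}
The chain map $T^N$ is homotopic to the identity through the elementary map $1+T+\dots+T^{N-1}$, and similarly for $T'^N$. So we may replace $f_i$ by $T'^Nf_i$ and $g_i$ by $T^Ng_i$, adjusting $h$ and $h'$. This does not change the maps induced on homology at $t=1$. By \eqref{eq:absorb}, we may thus assume that
\[
f_i(X[t])\subset tY[t],\qquad g_i(Y[t])\subset tX[t].
\]
Then $h$ preserves $X[t]$. Indeed, for $x\in X[t]$ we have $(1-T)hx\in X[t]$, hence $(1-T^N)hx\in X[t]$ for all $N$, while $T^Nhx\in X[t]$ for $N\gg0$. In the same way $h'$ preserves $Y[t]$.

From now on we restrict all these maps to $X[t]$ and $Y[t]$. There $T$ and $T'$ are nilpotent modulo $t$, so $d$ and $d'$ are injective. By \eqref{eq:htpy}, $d'h'f_0=d'f_1h$ and $dhg_0=dg_1h'$. Hence $h'f_0=f_1h$ and $hg_0=g_1h'$. Together with \eqref{eq:htpy}, this says that
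\[
\Omega(t)=\begin{bmatrix}d&g_0\\-f_1&h'\end{bmatrix}\quad\text{has inverse}\quad\begin{bmatrix}h&-g_1\\f_0&d'\end{bmatrix}.
\]
(This is a matricial coupling in the sense of \cite{bgk}.) Both matrices are polynomials whose coefficients are endomorphisms of the polarized space $X\oplus Y$. At $t=0$ we have $f_i=0$, $g_i=0$ and $d'=h'=1$, so $\Omega(0)=(1-T(0))\oplus1$ is unipotent. By Proposition \ref{prop:delta} iii),
\begin{equation}\label{eq:one}
\Delta(\Omega(1))=1.
\end{equation}

\emph{Step 3: the complexes at $t=1$.} Set $t=1$ in all maps, and regard $X$ as a subspace of $\bigoplus_{v\in E^0}vLv$. For $a\in P_E$ we have $\theta_i^*a\theta_j\in P_F^*P_F\subset W_F$. Thus $X_E\subset X$. If $a$ is a sufficiently long path of $E$, then $\theta_i^*a\theta_j=\sum_l\theta_i^*\theta_l\hat a_{lj}$ has only components of positive $F$-degree, by Proposition \ref{prop:normal} iii). Hence the inclusion $X_E\subset X$ is a morphism, where $X_E$ is polarized by $E$-degree.

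By Proposition \ref{prop:bounded} and \eqref{eq:long}, $P_F\eta_jJ_E^N\subset P_E$ for all $j$ and $N\gg0$. So
\[
(\eta_i\alpha)^*P_F\eta_j\alpha\subset P_E^*P_E\subset W_E
\]
for the paths $\alpha$ of $E$ of length $N$. Taking adjoints as well, we get $T^NX\subset X_E$. The map $T^N:X\to X_E$ is a morphism, because its composite with the inclusion is. Let $\Pi:X\to H_E$ be its composite with the projection given by \eqref{eq:split}. Then $\Pi$ is an idempotent morphism which commutes with $T$. Hence $X=H_E\oplus X'$ as polarized spaces, where $X'=\Ker\Pi$ contains $X'_E$ and $T^NX'\subset X'_E$. By Lemma \ref{lem:nil} and \eqref{eq:core}, $d$ is invertible on $X'$, and
\begin{equation}\label{eq:cores}
\Delta(d|_{X'})=\chi(I-A_E^t),\qquad\Delta(d'|_{X'_F})=\chi(I-A_F^t).
\end{equation}

Let $\bar f:H_E\to H_F$ be $f_0$ followed by the projection $Y\to H_F$, and let $\bar g:H_F\to H_E$ be the restriction of $g_1$. Under our identifications, $\bar f$ is the identity of $HH_0(L)$ and $\bar g$ is the identity of $HH_1(L)$. For $a\in P_E$ we have
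\[
[a]=\sum_i[a\theta_i\eta_i]=\sum_i[\hat a_{ii}]\in[P_F]
\]
in $HH_0(L)$. By symmetry, $[P_E]=[P_F]$. So by \eqref{eq:plus}, the isomorphisms $\bar f$ and $\bar g$ preserve the positive parts exactly, and not merely up to finite rank. Since they commute with $*$, they also preserve the negative parts.

\emph{Step 4: computation of $\Delta(\Omega(1))$.} Apply \eqref{eq:schur} to the block $d|_{X'}$ of $\Omega(1)$. We get $\Delta(\Omega(1))=\Delta(d|_{X'})/\Delta(\Omega')$, where
\[
\Omega'=\begin{bmatrix}\Pi h&-\Pi g_1\\f_0&d'\end{bmatrix}
\]
is the compression of $\Omega(1)^{-1}$ to $H_E\oplus Y$. Now apply \eqref{eq:schur} to the block $d'|_{X'_F}$ of $\Omega'$. As $d'=0\oplus d'|_{X'_F}$ on $Y=H_F\oplus X'_F$, we get $\Delta(\Omega')=\Delta(d'|_{X'_F})\Delta(\Omega'')$, where, for some morphism $c$,
\[
\Omega''=\begin{bmatrix}c&-\bar g\\\bar f&0\end{bmatrix}=\begin{bmatrix}1&c\bar f^{-1}\\0&1\end{bmatrix}\begin{bmatrix}0&-\bar g\\\bar f&0\end{bmatrix}\quad\text{on }H_E\oplus H_F.
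\]
The first factor is unipotent. The second preserves the positive and negative parts of a space with no part of degree zero. Hence $\Delta(\Omega'')=1$, by Proposition \ref{prop:delta}. Now \eqref{eq:one} and \eqref{eq:cores} give $\chi(I-A_E^t)=\chi(I-A_F^t)$.
\end{proof}

\section{Classification theorems}\label{sec:class}

The sufficiency of \eqref{intro:bf} and \eqref{intro:det} is known, and ultimately rests on Franks' classification up to flow equivalence; compare \cite{alps}. We record the form we need.

\begin{prop}\label{prop:known}
If \eqref{intro:bf} and \eqref{intro:det} hold, then $L(E)\cong L(F)$ as $*$-algebras, for every $\ell$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:room} there is $x\in\cS(E)$ with $x^*x=1$ whose range $q$ lies in $L(E_c)$. Then $L(E)\cong qL(E_c)q$. The latter is the convolution $*$-algebra of the reduction of the groupoid of $E_c$ to a nonempty clopen set, whose class in $\BF(E_c)$ is $[1]_E$. The same holds for $F$. By \cite[Theorem 6.2]{matui}, two such reductions, for irreducible matrices which are not permutation matrices, are isomorphic provided that the determinants agree and some isomorphism of the Bowen-Franks groups matches the classes of the clopen sets.
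\end{proof}

\begin{proof}[Proof of Theorems \ref{intro:main} and \ref{intro:iso}]
The stated conditions are sufficient by Theorem \ref{intro:lift} i) and Proposition \ref{prop:known}.

Conversely, suppose that $L(E)$ and $L(F)$ are $*$-homotopy equivalent. Forget the involutions and extend scalars to a residue field of $\ell$. We obtain a unital homotopy equivalence, and \eqref{intro:bf} follows from \eqref{eq:k0}. This completes the proof of Theorem \ref{intro:main} i).

Leavitt path algebras of finite graphs are finitely presented. Hence any $*$-isomorphism, and any $*$-homotopy equivalence together with its inverse and homotopies, is defined over a finitely generated $*$-subring $\ell_1\subset\ell$. If $-1$ is not positive in $\ell$, Lemma \ref{lem:point} lets us extend scalars from $\ell_1$ to $\C$ with complex conjugation. By Lemma \ref{lem:constant}, the resulting $*$-homotopy equivalence is a $*$-isomorphism. So \eqref{intro:det} holds by Theorem \ref{thm:det}.

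Finally, suppose that $\Z\subset\ell$, that the involution is trivial and that $L(E)$ and $L(F)$ are $*$-isomorphic. Then $\ell_1\otimes\Q$ is a nonzero finitely generated $\Q$-algebra, so it maps to $\C$. Now Theorem \ref{thm:det}, for the trivial involution, gives \eqref{intro:det}.
\end{proof}

Homotopy equivalences are unital, so an isomorphism of Bowen-Franks groups which does not preserve the distinguished element is not induced by one. In that case it is enough to stabilize by the upper left corner inclusion $\iota_1:R\to M_2R$, where $M_2R$ has the conjugate transpose involution. Following \cite{cor}, a $*$-homomorphism $\phi:L(E)\to L(F)$ is called \emph{very full} if $x^*x=1$ for some $x\in\phi(1)L(F)$.

\begin{thm}\label{thm:nonunital}
Assume that $-1$ is positive in $\ell$, and let $\xi:\BF(E)\iso\BF(F)$ be any isomorphism. Then there are very full $*$-homomorphisms $\phi:L(E)\to L(F)$ and $\psi:L(F)\to L(E)$, defined over $\Z$ and inducing $\xi$ and $\xi^{-1}$, such that $\iota_1\psi\phi\sim^*\iota_1$ and $\iota_1\phi\psi\sim^*\iota_1$.
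\end{thm}
\begin{proof}
First let $G$ be a graph and $x\in\cS(G)$ with $x^*x=1$, and put $\ad(x)(a)=xax^*$. The unitary matrix
\[
w=\begin{bmatrix}x&1-xx^*\\0&x^*\end{bmatrix}
\]
satisfies $w\iota_1(a)w^*=\iota_1(xax^*)$, and so does $w\diag(1,u)$ for $u\in\Gamma(1)$. By \eqref{eq:picard} we can choose $u$ so that $w\diag(1,u)$ represents the identity arrow of the object $(1,1)$ of $\fP(G)$. By Lemma \ref{lem:eichler}, this matrix then lies in $\cU(M_2L(G))_0$. Hence
\begin{equation}\label{eq:ad}
\iota_1\ad(x)\sim^*\iota_1.
\end{equation}

By Lemma \ref{lem:room} ii), every element of $\BF(F)$ is the class of a projection. So $\xi[1]_E-[1]_F=\sum_{i=1}^m[w_i]$ for some $m\ge1$ and $w_i\in F^0$. Form $F'$ by adding to $F$ a vertex $v_0$ and, for each $i$, an edge from $v_0$ to $w_i$. Then $F'$ is purely infinite simple, $\BF(F')=\BF(F)$ and $[1]_{F'}=\xi[1]_E$. The inclusion $\inc$ identifies $L(F)$ with $pL(F')p$, where $p=1-v_0$.

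Choose $x:1\into p$ in $\cS(F')$, and let $\kappa:L(F')\to L(F)$ be the corestriction of $\ad(x)$. Let $\phi'$ and $\psi'$ be the maps given by Theorem \ref{intro:lift} for $E$ and $F'$, and put $\phi=\kappa\phi'$ and $\psi=\psi'\inc$. These induce $\xi$ and $\xi^{-1}$, and are very full by Lemma \ref{lem:room} i). Since $\inc\kappa=\ad(x)$ and $\kappa\inc=\ad(xp)$, we obtain from \eqref{eq:ad} and Theorem \ref{intro:lift} i) that
\[
\iota_1\psi\phi\sim^*\iota_1\psi'\phi'\sim^*\iota_1,\qquad\iota_1\phi\psi\sim^*\iota_1\kappa\inc\sim^*\iota_1.\qedhere
\]
\end{proof}

\end{document}
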